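\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\def\PM{\mathbb P}
\def\OC{\mathcal O}
\def\ZC{\mathcal Z}
\def\e{\varepsilon}
\newcommand{\hyp}[1]{\begin{center}\fbox{\parbox{0.85\textwidth}{{\bf Hypothesis.} \it #1}}\end{center}}

\title{Negative curvature and the genus of curves on surfaces with $c_2<3c_1^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective surface with $c_2<3c_1^2$ carries a Finsler metric of negative holomorphic curvature if and only if its curves satisfy a numerical condition of Demailly. On a minimal surface of general type in this range, we bound the canonical degree of all but finitely many curves by an explicit multiple of $2g-2$. For $c_1^2\ge 2c_2$ this gives Vojta's conjectured inequality with the optimal constant $2+\e$. On every surface of degree $d\ge8$ in $\PM^3$ with at worst $ADE$ singularities, all but finitely many curves satisfy $2g-2\ge(\frac{d-7}{3}-\e)\deg C$. The main tool is a non-vanishing theorem for Higgs bundles, which takes the place of symmetric differentials.
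\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bonnaf\'e and Sarti \cite{BS} obtain K3 surfaces as quotients of surfaces $\ZC(f)\subset\PM^3$ with $ADE$ singularities, where $f$ is an invariant of a complex reflection group. The degrees $8$, $12$ and $20$ occur for $G_{28}$, $G_{30}$ and $G_{31}$. Invariant surfaces are a classical source of large configurations of nodes and lines, and the size of these configurations is limited by Miyaoka's inequality. For instance, the octic of $G_{31}$ attains Miyaoka's bound for skew lines \cite{Bon}. Curves of high degree with arbitrary singularities are harder to control. The surfaces are special, so deformation arguments do not apply, and a smooth surface in $\PM^3$ has no symmetric differentials. We show that the Higgs bundle behind Miyaoka's inequality controls all curves as soon as $c_2<3c_1^2$. For surfaces in $\PM^3$ of general type this means $d\ge8$.

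Let $C$ be an irreducible curve on a smooth complex projective surface $S$. Let $g(C)$ be its geometric genus and let $m_t$ be the multiplicities of its local branches. Put
$$\tau(C)=2g(C)-2-\sum_t(m_t-1).$$
A \emph{Finsler metric} on $S$ is a smooth hermitian metric on the tautological line bundle over the space of tangent lines. It has \emph{negative holomorphic curvature} if, for some $c>0$, it induces on every immersed holomorphic disc a metric of Gaussian curvature at most $-c$. Demailly \cite[\S8]{Dem} observed that such a metric forces $\tau(C)>0$ for every curve. Our first result is the converse.

\begin{theorem}\label{main}
Let $S$ be a smooth projective surface with $c_2<3c_1^2$. The following are equivalent:
\begin{itemize}
\item[(a)] $S$ carries a Finsler metric of negative holomorphic curvature;
\item[(b)] $\tau(C)>0$ for every irreducible curve $C\subset S$.
\end{itemize}
The metric can then be taken strongly pseudoconvex.
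\end{theorem}

The second result makes no assumption on the curves of $S$. It shows in particular that only finitely many curves can violate (b). For $S$ minimal of general type, set
$$\lambda(S)=\min\left(\frac12,\ \frac23-\sqrt{\frac{3c_2-c_1^2}{18\,c_1^2}}\right).$$
Then $\lambda(S)>0$ exactly when $c_2<3c_1^2$, and $\lambda(S)=\frac12$ exactly when $c_1^2\ge2c_2$.

\begin{theorem}\label{height}
Let $S$ be a minimal surface of general type with $c_2<3c_1^2$, and let $0<\lambda<\lambda(S)$. All but finitely many irreducible curves $C\subset S$ satisfy
$$2g(C)-2\ \ge\ \tau(C)\ \ge\ \lambda\,K_S\cdot C.$$
In particular, if $c_1^2\ge2c_2$ and $\e>0$, then $K_S\cdot C\le(2+\e)(2g(C)-2)$ with finitely many exceptions.
\end{theorem}

\begin{cor}\label{p3}
Let $d\ge8$ and $\e>0$.
\begin{itemize}
\item[(a)] On any surface of degree $d$ in $\PM^3$ with at worst $ADE$ singularities, all but finitely many irreducible curves satisfy $2g(C)-2\ge(\frac{d-7}3-\e)\deg C$.
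\item[(b)] A very general surface of degree $d$ in $\PM^3$ carries a Finsler metric of negative holomorphic curvature.
\end{itemize}
\end{cor}

These statements compare with earlier work as follows.
\begin{itemize}
\item[-] For $c_1^2>c_2$, Bogomolov \cite{Bog} proved that curves of given genus form a bounded family, and Miyaoka \cite{Miy08} gave an explicit linear bound for $K_S\cdot C$. When $c_1^2=2c_2$, his coefficient of $2g-2$ is $3$. The coefficient $2+\e$ is the one in Vojta's conjecture (see \cite{ACG,CR}). It cannot be lowered below $2$: the Hecke correspondences on the square of a compact Shimura curve satisfy $K_S\cdot C=2(2g-2)$ \cite{ACG}.

\item[-] For $c_1^2>2c_2$, Miyaoka proved that the cotangent bundle is almost everywhere ample (see \cite[\S2]{DEG}). This was used by Lu and Yau to study entire curves, and McQuillan \cite{McQ} treated entire curves for $c_1^2>c_2$. These arguments rest on symmetric differentials.

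\item[-] The Green--Griffiths--Lang conjecture for all surfaces of general type has just been announced \cite{Ent}; see also \cite{SMT}. We do not use it, and it does not give Theorem~\ref{main}: there are Kobayashi hyperbolic surfaces with no negatively curved Finsler metric \cite[\S8]{Dem}.
\end{itemize}
Our method gives nothing for $c_2\ge3c_1^2$, and so nothing in degrees $5$, $6$ and $7$. The finite set in Theorem~\ref{height} is not effective. The constant $3$ is also the one in Cheung's inequality $c_2\le3c_1^2$ for K\"ahler--Einstein surfaces of negative holomorphic sectional curvature \cite{Che}.

The idea is to replace $\Sym^m\Omega_S$ by the $m$-th symmetric power of Simpson's Higgs bundle $\Omega_S\oplus\OC_S$. After twisting by $K_S^{-m}$, its second Chern character is asymptotic to $\frac{m^4}{24}(3c_1^2-c_2)$. Theorem~\ref{nonvan} turns the positivity of this number into a singular metric whose Higgs curvature is seminegative. Along a curve, the $m$-th power of the conormal line is killed by the Higgs field, so it inherits this negativity.

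Several ingredients are borrowed. The combination of Hahn--Banach duality with a nonlinear equation follows Lamari \cite{Lam} and Popovici \cite{Pop}; our equation is a variant of Bradlow's vortex equation \cite{Bra}. The use of kernels of Higgs fields to build Finsler metrics comes from Viehweg and Zuo \cite{VZ}. The computation in Section~\ref{webs} is modelled on Miyaoka's.

Section~\ref{prelim} fixes notation. Sections~\ref{higgs} and~\ref{regul} treat general graded Higgs bundles on surfaces. The three statements above are proved in Section~\ref{surf}, except for one case which is left to Section~\ref{webs}. The vortex equation is solved in Appendix~\ref{vortex}.

\section{Notation, preliminaries}\label{prelim}

For a $(1,1)$-form $\gamma=i\sum\gamma_{a\bar b}\,dz_a\wedge d\bar z_b$ and a tangent vector $v$, we write $\gamma[v]=\sum\gamma_{a\bar b}v_a\bar v_b$. We put $\Delta_v\varphi=(i\partial\bar\partial\varphi)[v]$. If $h$ is a hermitian form, $h(s)$ means $h(s,s)$. If $h$ is a metric on a holomorphic bundle, $\Theta_h$ is $i$ times its Chern curvature. For a local holomorphic section $s$,
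\begin{equation}\label{bochner}
\Delta_v\,h(s)=h(\nabla_vs)-h(\Theta_h[v]s,s).
\end{equation}

\subsection{Tangent lines}
Let $S$ be a smooth projective surface and $K=K_S$. Let $\pi:P\to S$ be the bundle of lines in $T_S$, with tautological bundle $\OC(-1)$, and let $\xi=c_1(\OC(1))$. We omit $\pi^*$ from the notation for divisor classes. Then
\begin{equation}\label{inter}
\xi^3=c_1^2-c_2,\qquad \xi^2\cdot F=K\cdot F,\qquad \xi\cdot F\cdot F'=F\cdot F'
\end{equation}
for divisors $F,F'$ on $S$. Let $N\subset\pi^*\Omega_S$ be the annihilator of $\OC(-1)$, so that $c_1(N)=K-\xi$. Let $V=d\pi^{-1}(\OC(-1))\subset T_P$.

The normalization of a curve $C\subset S$ lifts to a curve $\tilde C$ in $P$ tangent to $V$. The differential maps its tangent bundle to $\OC(-1)$ with zeros of orders $m_t-1$. Hence
\begin{equation}\label{tau}
\xi\cdot\tilde C=\tau(C).
\end{equation}
Every irreducible curve tangent to $V$ is such a lift or a fibre of $\pi$.

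If $u$ is an immersed disc and $\tilde u$ is its lift, a Finsler metric satisfies $i\partial\bar\partial\log\|u'\|^2=\tilde u^*\Theta_{\OC(1)}$. With \eqref{tau}, this proves (a)$\Rightarrow$(b) in Theorem~\ref{main}. It also shows that a metric on $\OC(1)$ whose curvature is positive on $V$ gives a Finsler metric of negative holomorphic curvature. Positivity on vertical vectors is strong pseudoconvexity.

\subsection{Harmonic measures}
Let $Y$ be a projective manifold with a K\"ahler metric. A positive measure $\mu$ on the total space of $T_Y$ is \emph{harmonic} if $\int|v|^2d\mu<\infty$ and $\int\Delta_v\varphi\,d\mu(v)=0$ for all $\varphi\in C^\infty(Y)$. This is a way of writing a positive $\partial\bar\partial$-closed current of bidimension $(1,1)$. For a line bundle $M$, the number
$$\deg_\mu M=\int\Theta_M[v]\,d\mu(v)$$
does not depend on the metric. The next lemma is a simple case of Bassanelli's cut-off theorem \cite{Bas}.

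\begin{lemma}\label{cut}
Let $\mu$ be harmonic and let $Z\subsetneq Y$ be an algebraic subset.
\begin{itemize}
\item[(a)] The part of $\mu$ lying over $Z$ is harmonic, and is carried by vectors tangent to $Z$.
\item[(b)] Assume that $Z$ is irreducible, that $\mu$ lies over $Z$, and that $\mu$ has no mass over any proper algebraic subset of $Z$. Then $\mu$ lifts to a harmonic measure on any projective resolution $X$ of $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take sections $s_i$ of an ample line bundle which generate the ideal of $Z$, scaled so that $\psi=\log\sum|s_i|^2\le0$. Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi(0)=1$. The functions $\chi_n=\chi(\psi/n)$ vanish near $Z$, tend to $1$ off $Z$, and satisfy $\Delta_v\chi_n\ge-C|v|^2/n$. Harmonicity, applied to $\chi_n$ and to $\chi_n^2$, gives
\begin{equation}\label{cutoff}
\int\bigl(|\Delta_v\chi_n|+|\partial_v\chi_n|^2\bigr)\,d\mu\longrightarrow0.
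\end{equation}
Expanding $\int\Delta_v(\chi_n\varphi)\,d\mu=0$, we see that the part of $\mu$ over $Y\setminus Z$ is harmonic. So is the part over $Z$. Testing the latter against $\sum|s_i|^2$ gives $ds_i(v)=0$ almost everywhere.

(b) By (a), $\mu$ lifts to $T_X$. Embed $X$ in a projective space. The resulting rational map on $Z$ is given by sections $t_i$ of a line bundle on $Y$. The functions $\log(\e+\sum|t_i|^2)$ have $\Delta_v\ge-C|v|^2$, with $C$ independent of $\e$. By Fatou's lemma, $\int|v|_X^2\,d\mu<\infty$.

Now let $\chi_n$ be the cut-off functions of a proper algebraic subset of $Z$ outside which $X\to Z$ is an isomorphism. If $\varphi\in C^\infty(X)$, then $\chi_n\varphi$ extends smoothly to $Y$. We conclude by \eqref{cutoff} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Higgs bundles}\label{higgs}

\hyp{In Sections~\ref{higgs} and~\ref{regul} and in Appendix~\ref{vortex}, $X$ is a smooth projective surface with a K\"ahler form $\omega$. We fix a holomorphic bundle $E=E_0\oplus\dots\oplus E_m$ and holomorphic maps $\theta:E_j\to E_{j-1}\otimes\Omega_X$ with $\theta\wedge\theta=0$. All hermitian forms on $E$ make the $E_j$ orthogonal.}

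We set $E_{-1}=E_{m+1}=0$ and $dV=\omega^2/2$. The contraction of $(1,1)$-forms with $\omega$ is written $\tr_\omega$.

\subsection{Curvature}
The Higgs curvature of a metric $h$ is the $(1,1)$-form $R_h$ defined by
$$R_h[v]=\Theta_h[v]+\theta_v\theta_v^*-\theta_v^*\theta_v.$$
It preserves each $E_j$. The curvature of the connection $\nabla+\theta+\theta^*$ is $-iR_h+A+A^*$, where $A=\nabla^{1,0}\theta$ has type $(2,0)$. As in \cite[\S3]{Sim}, the Chern--Weil formula gives
\begin{equation}\label{cw}
\int_X\tr(R_h\wedge R_h)=8\pi^2\ch_2(E)+2\int_X\tr(A\wedge A^*)\ \ge\ 8\pi^2\ch_2(E).
\end{equation}

The condition $R_h\le0$ can be expressed by inequalities which are linear in $h$. On a coordinate open set, let $v$ be a constant vector field, and let $s$ and $u$ be holomorphic sections of $E_j$ and $E_{j+1}$. Put
$$L_{v,s,u}(h)=\Delta_v\,h(s)+h(\theta_vs)-2\operatorname{Re}h(s,\theta_vu)+h(u).$$
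If $h$ is a smooth metric, \eqref{bochner} gives
\begin{equation}\label{L}
L_{v,s,u}(h)=h(\nabla_vs)+h(u-\theta_v^*s)-h(R_h[v]s,s).
\end{equation}
At a given point, the first two terms can be made zero for any value of $s$. So $R_h[v]\le0$ for all $v$ if and only if all the $L_{v,s,u}(h)$ are nonnegative.

We call $h$ a \emph{seminegative pseudo-metric} if it is a bounded measurable field of positive semidefinite forms and all the $L_{v,s,u}(h)$ are nonnegative distributions.

\subsection{A non-vanishing theorem}

\begin{theorem}\label{nonvan}
Assume that $\ch_2(E)>0$ and that each $E_j$ has a metric for which $\tr_\omega\Theta$ is negative definite. Then $E$ has a nonzero seminegative pseudo-metric.
\end{theorem}

\begin{proof}
Multiply the given metric on $E_j$ by $t^j$, with $t$ large. This makes $\theta$ small, so we get a metric $k$ on $E$ with $\tr_\omega R_k<0$.

Let $\mathcal H$ be the real bundle of hermitian forms on $E$. Its dual $\mathcal H^*$ is spanned by the tensors $s\otimes\bar s$ with $s$ in some $E_j$. Consider the finite sums
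\begin{equation}\label{cone}
c(h)=\sum_a\int_X\chi_a\,L_{v_a,s_a,u_a}(h)\,dV,
\end{equation}
where the $\chi_a\ge0$ are test functions. After integration by parts, each $c$ is a smooth section of $\mathcal H^*$. These sections form a convex cone $\mathcal C$.

We claim that no element of $\mathcal C$ is everywhere negative definite. Suppose that $c$ is. This is an open condition, so after adding small terms to \eqref{cone} we may assume that
$$\sigma=\sum_a\chi_a|v_a|^2\,s_a\otimes\bar s_a$$
is everywhere positive definite. Let $\eta_a$ be the semipositive $(1,1)$-form such that $\gamma\wedge\eta_a=\gamma[v_a]\,dV$ for all $\gamma$. It satisfies $\tr_\omega\eta_a=|v_a|^2$. For a metric $h$, put
$$\Sigma_h=\sum_a\chi_a\,\eta_a\otimes h(\,\cdot\,,s_a)s_a.$$
By Proposition~\ref{solve}, we can choose $h$ so that $\tr_\omega(R_h+\Sigma_h)=0$. The form $R_h+\Sigma_h$ is then hermitian and primitive, so $\tr\,(R_h+\Sigma_h)^2\le0$ at each point.

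On the other hand, $\int\tr(R_h\wedge R_h)>0$ by \eqref{cw}. By \eqref{L},
$$\int_X\tr(R_h\wedge\Sigma_h)=\sum_a\int_X\chi_a\,h(R_h[v_a]s_a,s_a)\,dV\ \ge\ -c(h)>0.$$
Finally,
$$\tr(\Sigma_h\wedge\Sigma_h)=\sum_{a,b}\chi_a\chi_b\,|h(s_a,s_b)|^2\,\eta_a\wedge\eta_b\ge0.$$
Hence $\int\tr\,(R_h+\Sigma_h)^2>0$. This contradiction proves the claim.

The negative definite sections form an open convex cone in $C^0(X,\mathcal H^*)$, disjoint from $\mathcal C$. By the Hahn--Banach theorem, there is a nonzero $\mathcal H$-valued measure $h=\bigoplus h_j$ which is positive semidefinite and nonnegative on $\mathcal C$. Thus all the distributions $L_{v,s,u}(h)$ are nonnegative.

It remains to show that $h$ is bounded. Taking $u=0$ gives
\begin{equation}\label{qpsh}
\Delta_v\,h_j(s)\ge-h_{j-1}(\theta_vs).
\end{equation}
If $j=0$, or if $h_{j-1}$ is bounded, then $h_j(s)+C|z|^2$ is locally plurisubharmonic for some $C$. So it is a function which is locally bounded above. It is also nonnegative. Induction on $j$ finishes the proof.
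\end{proof}

\section{Regularization}\label{regul}

A pseudo-metric could vanish along many curves. We now show that, up to a small loss, only an algebraic subset matters.

\hyp{In this section, $h$ is a nonzero seminegative pseudo-metric on $E$, and $E_{j+1}\otimes T_X\to E_j$ is generically surjective for $0\le j<m$. The map $\pi:Y\to X$ is the identity or a $\PM^1$-bundle. We fix a line subbundle $M\subset\pi^*E_m$ such that the lines $M_y$, $y\in\pi^{-1}(x)$, span $E_{m,x}$ for every $x$.}

Put $V_M=\{v\in T_Y:\theta_{d\pi(v)}M=0\}$.

\begin{pro}\label{reg}
For every $\delta>0$, there is an algebraic subset $Z\subsetneq Y$ with the following property. If $\mu$ is a harmonic measure carried by $V_M$, with no mass over $Z$, then
$$\deg_\mu M\le\delta\int|d\pi(v)|^2\,d\mu(v).$$
In particular, $\deg_\mu M\le0$ if $\mu$ has no mass over any proper algebraic subset.
\end{pro}

\subsection{Local smoothing}
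Cover $X$ by finitely many coordinate balls $U_a$. We assume that the coordinates, and frames of the $E_j$, are defined on a neighbourhood of $\overline U_a$. Let $\rho_r$ be the dilates of a radial mollifier, with $\rho_r$ supported in $\{r/2\le|z|\le r\}$. Let $k_a$ be the standard metric in the chosen frames, multiplied by $C'e^{C|z|^2}$ with $C$ and $C'$ large. Put
$$h^{a,r}=h*\rho_r+r\,k_a.$$
These are smooth metrics on $U_a$. As $r\to0$, they converge to $h$ boundedly and almost everywhere.

\begin{lemma}\label{local}
For $r$ small, the following hold.
\begin{itemize}
\item[(a)] The Higgs curvature of $h^{a,r}$ is $\le0$.
\item[(b)] For each $\delta>0$ there is $\ell>0$ such that $h^{a,r}\le e^\delta h^{b,e^\ell r}$ on $U_a\cap U_b$, for all $a,b$ and all $r\le r_0(\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A translate of $h$ is seminegative for the corresponding translate of $\theta$. Since $h$ is bounded, it follows that
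$$L_{v,s,u}(h*\rho_r)\ge-C_0r(|s|^2+|u|^2)\qquad(|v|=1).$$
For $C$ large, $R_{k_a}[v]\le-1$. By \eqref{L}, $L_{v,s,u}(k_a)\ge C_0(|s|^2+|u|^2)$ once $C'$ is large too.

(b) Let $e\in E_{j,x}$ be a unit vector, and extend it as a constant section in the frame of $U_b$. By \eqref{qpsh}, $w=h(e)+C_0|z-x|^2$ is nonnegative and subharmonic in the coordinates of $U_b$. Here $C_0$ is large and independent of $x$ and $e$. The constant extensions of $e$ in the two frames differ by $O(r)$ at distance $r$ from $x$. Hence
$$h^{a,r}_x(e)\le\sup_{B(x,C_0r)}w+C_0r.$$
Put $r'=e^\ell r$. If $z\in B(x,C_0r)$, then $B(z,r'/2-C_0r)\subset B(x,r'/2)$. For $\ell$ large, the mean value inequality therefore bounds the supremum by $e^\delta$ times the mean of $w$ on $B(x,r'/2)$. This mean is at most
$$(w*\rho_{r'})(x)\le(h*\rho_{r'})_x(e)+C_0r'^2.$$
For $\ell$ large and $r$ small, the term $r'k_b(e)$ absorbs both error terms.
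\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{lower}
For every $\e>0$, there is an algebraic subset $Z_\e\subsetneq Y$ with the following property. If $y\in\pi^{-1}(U_a)\setminus Z_\e$ and $0\ne e\in M_y$, then $h^{a,r}(e)\ge r^\e$ for all $r$ small enough.
\end{lemma}

\begin{proof}
\emph{First step: almost everywhere, $h_m=0$ implies $h=0$.} Let $u$ be a local holomorphic section of $E_{j+1}$ and put $s=\theta_vu$. The inequality $L_{v,s,tu}(h)\ge0$ reads
$$L_{v,s,0}(h)\ge2t\,h(s)-t^2h(u)\qquad(t>0).$$
The left side is a Radon measure which does not depend on $t$. Restrict to the set $\{h_{j+1}=0\}$ and let $t\to\infty$. We find that $h(s)=0$ almost everywhere on this set. The sections $s$ generically span $E_j$, and descending induction gives the claim.

\emph{Second step: a quasi-plurisubharmonic minorant.} Let $p\ge1$ be the largest rank taken by $h$ on a set of positive measure. The bundle $\bigwedge^pE$ is a graded Higgs bundle. Let $i$ be the least degree in which $\bigwedge^ph$ is not almost everywhere zero, and let $q$ be its component of degree $i$.

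The metrics $\bigwedge^ph^{a,r}$ have Higgs curvature $\le0$, so they satisfy \eqref{qpsh}. Let $r\to0$. By the choice of $i$, the right side of \eqref{qpsh} tends to $0$ in $L^1$. So $q(\zeta)$ is plurisubharmonic for every local holomorphic section $\zeta$ of degree $i$. The mollifications of $q$ in a local frame have the same property. By the usual criterion (replace $\zeta$ by $e^f\zeta$ with $f$ holomorphic), their logarithms are plurisubharmonic on the total space, or identically $-\infty$.

Choose sections $\zeta_\alpha$ which generate the part of degree $i-m$ of $\bigwedge^{p-1}E$, after twisting by an ample hermitian line bundle. Fix a smooth metric on $M$. For a unit vector $e\in M_y$, put
$$\psi(y)=\log\sum_\alpha q(e\wedge\zeta_\alpha).$$
By the previous paragraph, $\psi$ agrees almost everywhere with a quasi-plurisubharmonic function on $Y$, or with $-\infty$.

The second case does not occur. Indeed, at almost every $x$ with $q_x\ne0$, the form $h_x$ has rank $p$, the line $\bigwedge^p(E_x/\ker h_x)$ has degree $i$, and $h_{m,x}\ne0$. The spanning hypothesis gives $h_x(e)>0$ for general $y\in\pi^{-1}(x)$. Completing $e$ to a homogeneous basis of $E_x/\ker h_x$ shows that $\psi(y)>-\infty$.

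Since $h$ is bounded, Hadamard's inequality gives $e^\psi\le C\,h(e)$ almost everywhere.

\emph{Third step: Lelong numbers.} Let $\nu(y)$ be the Lelong number of $\psi$, that is, the limit of the mean of $\psi$ on $B(y,r)$ divided by $\log r$. By Siu's theorem \cite{Siu}, $Z_\e=\{\nu\ge\e\}$ is a proper analytic subset of $Y$. It is algebraic because $Y$ is projective.

By Jensen's inequality, the mean of $h(e)$ on $B(y,r/2)$ is at least $r^{\nu(y)+o(1)}$. On this ball, the unit vector $e$ can be taken within $O(r)$ of its value $e_y$ at the centre. As in the proof of Lemma~\ref{local}(b), the mean is therefore at most
$$C(h*\rho_r)(e_y)+Cr\le C'h^{a,r}(e_y).$$
The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{reg}}
Fix $\delta>0$, take $\ell$ as in Lemma~\ref{local}(b), and put $\e=\delta/(2\ell)$ and $Z=Z_\e$. For $T$ large and $0\ne e\in M_y$ with $\pi(y)\in U_a$, we average over scales:
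$$\Phi_a(e)=\frac1T\int_T^{2T}\log h^{a,\exp(-t)}(e)\,dt.$$
Let $v\in V_M$ and $w=d\pi(v)$. For the metric $h^{a,r}$, we have
$$\langle\Theta[w]e,e\rangle=\langle R[w]e,e\rangle-|\theta_w^*e|^2\le0.$$
Curvature decreases in holomorphic subbundles. So $\Delta_v\Phi_a(e)\ge0$ for every local holomorphic frame $e$ of $M$.

Let $D_T(y)$ be the maximum of $|\Phi_a-\Phi_b|$ over the charts containing $\pi(y)$. For a unit vector $e$, Lemma~\ref{local}(b) gives
$$\Phi_a(e)-\Phi_b(e)\le\delta+\frac1T\Bigl(\int_{T-\ell}^T-\int_{2T-\ell}^{2T}\Bigr)\log h^{b,\exp(-t)}(e)\,dt.$$
The integrand lies between $-t-C$ and $C$. If $y\notin Z$, it is at least $-\e t$ for $t$ large. Hence
\begin{equation}\label{disc}
D_T\le\delta+3\ell\ \text{ on }Y,\qquad\limsup_{T\to\infty}D_T\le2\delta\ \text{ on }Y\setminus Z.
\end{equation}

We glue as in \cite[\S3]{Dem92}. Choose, independently of $\delta$, test functions $\chi_a\ge0$ on $U_a$ with $\sum\chi_a^2=1$, and put
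$$\Phi=\delta\log\sum_a\chi_a^2\exp(\Phi_a/\delta).$$
Then $\exp\Phi$ is a smooth metric on $M$. We have $\chi_a^2\Delta_w\log\chi_a^2\ge-C|w|^2$ where $\chi_a>0$. For positive functions $f_a$, we also have
$$\Delta_v\log\sum f_a\ge\frac{\sum f_a\,\Delta_v\log f_a}{\sum f_a}.$$
It follows that
$$\Theta_M[v]=-\Delta_v\Phi(e)\le C_1\delta\exp(D_T/\delta)\,|d\pi(v)|^2\qquad(v\in V_M),$$
where $C_1$ depends only on the $\chi_a$. Integrate against $\mu$ and let $T\to\infty$. By \eqref{disc} and Fatou's lemma,
$$\deg_\mu M\le C_1\exp(2)\,\delta\int|d\pi(v)|^2d\mu.$$
Since $\delta$ was arbitrary, the proposition is proved.\qed

\section{Surfaces with $c_2<3c_1^2$}\label{surf}

\hyp{From now on, $S$ is a minimal surface of general type with $c_2<3c_1^2$. We use the notation $P$, $V$, $N$, $\xi$ of Section~\ref{prelim}.}

\subsection{The Higgs bundle}

\begin{lemma}\label{slope}
\begin{itemize}
\item[(a)] If $2n>m$, there is a K\"ahler form $\omega$ such that each bundle $\Sym^j\Omega_S\otimes K^{-n}$, $0\le j\le m$, has a metric with $\tr_\omega\Theta<0$.
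\item[(b)] If a line bundle $F$ has a nonzero map to $\Sym^k\Omega_S$, then $K\cdot F\le\frac k2K^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a K\"ahler form $\alpha$. For $\e>0$, the Aubin--Yau theorem \cite{Yau} gives a K\"ahler form $\omega$ in the class $2\pi K+\e[\alpha]$ with $\mathrm{Ric}\,\omega=-\omega+\e\alpha$. The induced metric on $\Sym^j\Omega_S$ has $\tr_\omega\Theta\le j$. Any line bundle $F$ has a metric with constant $\tr_\omega\Theta=4\pi F\cdot[\omega]/[\omega]^2$. This constant tends to $2K\cdot F/K^2$ as $\e\to0$. Taking $F=K$ gives (a). If (b) failed, then $\Sym^k\Omega_S\otimes F^{-1}$ would have both a nonzero section and a metric with $\tr_\omega\Theta<0$. This contradicts \eqref{bochner} and the maximum principle.
\end{proof}

\begin{pro}\label{generic}
Let $0<\lambda<\lambda(S)$ be rational, and fix a K\"ahler metric on $S$. For every $\delta>0$, there is an algebraic subset $Z\subsetneq P$ such that
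$$\deg_\mu\xi\ge\lambda\deg_\mu K-\delta\int|d\pi(v)|^2d\mu$$
for every harmonic measure $\mu$ carried by $V$ with no mass over $Z$.
\end{pro}

\begin{proof}
Put $b=1-\lambda$, and take $m$ large with $n=bm$ an integer. Let
$$E_j=\Sym^j\Omega_S\otimes K^{-n}\qquad(0\le j\le m).$$
Let $\theta_v$ be the derivation of the symmetric algebra given by contraction with $v$. These derivations commute, and $E_{j+1}\otimes T_S\to E_j$ is onto. If $x,y$ are the Chern roots of $\Omega_S$, then
$$2\ch_2(E)=\sum_{i,j\ge0,\ i+j\le m}(ix+jy-nK)^2=\frac{m^4}{12}\bigl((6b^2-4b+1)c_1^2-c_2\bigr)+O(m^3).$$
The leading coefficient is positive, because $b>\frac13+\sqrt{(3c_2-c_1^2)/(18c_1^2)}$. Also $b>\frac12$. By Lemma~\ref{slope}(a) and Theorem~\ref{nonvan}, $E$ has a nonzero seminegative pseudo-metric.

Take $Y=P$ and $M=N^m\otimes K^{-n}\subset\pi^*E_m$. The $m$-th powers of linear forms span $\Sym^m\Omega_S$. If $v\in V$, then $N$ vanishes on $d\pi(v)$, so $V\subset V_M$. Finally, $c_1(M)=m(\lambda K-\xi)$. It remains to apply Proposition~\ref{reg}.
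\end{proof}

\subsection{Proof of Theorem~\ref{height}}
Choose a rational $\lambda'$ with $\lambda<\lambda'<\lambda(S)$. Since $K$ is big, we can write $K\equiv A+D$, where $A$ is an ample and $D$ an effective $\mathbb Q$-divisor. Integration over a lift $\tilde C$ defines a harmonic measure carried by $V$. By Proposition~\ref{generic} and \eqref{tau}, there is an algebraic subset $Z\subsetneq P$ such that
$$\tau(C)\ge\lambda'K\cdot C-(\lambda'-\lambda)A\cdot C\qquad\text{whenever }\tilde C\not\subset Z.$$
If $C$ is not a component of $D$, the right side is at least $\lambda K\cdot C$.

A component of $Z$ which does not dominate $S$ contains only finitely many lifts. Let $Z'$ be a component which dominates $S$, and let $X$ be a resolution of it. The map $N\to\Omega_X$ defines a foliation on $X$. All but finitely many of the lifts contained in $Z'$ correspond birationally to invariant curves of this foliation.

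By Jouanolou's theorem (see \cite[Theorem~2.2]{DEG}), a foliation with infinitely many invariant algebraic curves has a rational first integral. In that case, after blowing up $X$, all but finitely many of these curves are components of smooth fibres of a morphism to a curve. Discarding finitely many more, they are not contained in the critical locus of $X\to S$. The normal bundle of such a curve is trivial, and it maps nontrivially to $\pi^*T_S/\OC(-1)=N^{-1}$. Hence $\tau(C)-K\cdot C\ge0$, which is more than required.\qed

\subsection{Proof of Theorem~\ref{main}}
We have already seen that (a) implies (b). Assume (b). Then $S$ contains no rational curve, so $K$ is nef and $c_2\ge0$. The inequality $c_2<3c_1^2$ gives $K^2>0$, and so the hypothesis of this section holds. As there is no $(-2)$-curve, $K$ is ample.

It suffices to find a metric on $\OC(1)$ whose curvature is positive on $V$. Fix any metric, with curvature $\Theta$. On the unit sphere bundle of $V$, consider the affine space of functions $v\mapsto\Theta[v]+\Delta_v\varphi$, with $\varphi\in C^\infty(P)$ real. Suppose that it contains no positive function. The Hahn--Banach theorem then gives a harmonic probability measure $\mu$ on this sphere bundle with $\deg_\mu\xi\le0$.

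Such harmonic probability measures form a compact convex set, so we may take $\mu$ to be an extreme point of it. By Lemma~\ref{cut}(a), the mass of $\mu$ over any algebraic subset is $0$ or $1$. Let $Z$ be the smallest algebraic subset of mass $1$. It is irreducible, its proper algebraic subsets have mass $0$, and $\mu$ is carried by unit vectors tangent to $Z$. In particular $Z$ is not a point. We show that $\deg_\mu\xi>0$ in each of the remaining cases.

\begin{itemize}
\item[(C)] \emph{$Z$ is a curve.} By Lemma~\ref{cut}(b), $\mu$ defines a harmonic distribution on the normalization of $Z$. This is a positive constant. So $Z$ is tangent to $V$, and $\deg_\mu\xi$ is a positive multiple of $\xi\cdot Z$. The latter is $1$ for a fibre, and $\tau(C)>0$ for a lift $\tilde C$.

\item[(V)] \emph{$Z=\pi^{-1}(C)$ for a curve $C$.} Outside $\tilde C$ and the fibres over the singular points of $C$, the vectors of $V$ tangent to $Z$ are vertical. Since $\OC(1)$ has a metric which is positive on the fibres, $\deg_\mu\xi>0$.

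\item[(P)] \emph{$Z=P$.} Proposition~\ref{generic} gives $\deg_\mu\xi\ge\lambda\deg_\mu K$ for some $\lambda>0$. Since $K$ is ample, either $\deg_\mu K>0$, or $\mu$ is carried by vertical vectors and we conclude as in (V).

\item[(H)] \emph{$Z$ is a surface which dominates $S$.} This is Proposition~\ref{horizontal} below.
\end{itemize}
This contradiction proves the theorem, subject to (H).\qed

\subsection{Proof of Corollary~\ref{p3}}
Let $S$ be the minimal resolution of a surface of degree $d\ge8$ with $ADE$ singularities. Then $K=(d-4)H$, $c_1^2=d(d-4)^2$ and $3c_2-c_1^2=2d(d-1)^2$. So
$$\lambda(S)=\frac23-\frac{d-1}{3(d-4)}=\frac{d-7}{3(d-4)}>0,$$
and (a) follows from Theorem~\ref{height}. For the pairs $(G_{28},8)$, $(G_{30},12)$ and $(G_{31},20)$ of \cite{BS}, the coefficient $(d-7)/3$ is $1/3$, $5/3$ and $13/3$.

For (b), we check condition (b) of Theorem~\ref{main} by the argument of Clemens and Voisin. Let $\mathcal S$ be the universal surface of degree $d$ and let $S$ be a very general fibre. The normalization map of any curve $C\subset S$ extends to a family over a base which is \'etale over the parameter space. Its normal sheaf is therefore a quotient of the pull-back of $T_{\mathcal S}$. So is the torsion-free quotient $N^{-1}|_{\tilde C}$ of this sheaf. The bundle $T_{\mathcal S}(1)|_S$ is globally generated \cite[Proposition~1.1]{Voi}. Hence $\tau(C)-K\cdot C+\deg C\ge0$, that is, $\tau(C)\ge(d-5)\deg C>0$.\qed

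\section{Horizontal surfaces}\label{webs}

We now settle case (H), by a second application of Theorem~\ref{nonvan}.

\begin{pro}\label{horizontal}
Assume that $K$ is ample. Let $Z\subset P$ be an irreducible surface which dominates $S$. Let $\mu$ be a harmonic probability measure on the unit sphere bundle of $V$, lying over $Z$, with no mass over any curve. Then $\deg_\mu\xi>0$.
\end{pro}

\begin{proof}
Write $Z\sim k\xi-F$, with $k\ge1$ and $F$ a divisor on $S$. Put
$$a=\frac{K\cdot F}{kK^2},\qquad\gamma=\frac{c_2}{c_1^2}<3.$$
The equation of $Z$ is a nonzero map $F\to\Sym^k\Omega_S$, so $a\le\frac12$ by Lemma~\ref{slope}(b).

Let $X$ be a projective resolution of $Z$, and consider the classes $D_u=(1-u)\xi+uK$ on $X$. By \eqref{inter},
$$\frac{D_u\cdot K}{kc_1^2}=1-(1-u)a,\qquad\frac{D_u^2}{kc_1^2}=1-(1-u)^2\gamma-(1-u^2)a.$$
We choose a number $U$ according to the sign of $a$.
\begin{itemize}
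\item If $a\le0$, take $U=1$. Then $\int_0^UD_u^2\,du=kc_1^2\,(1-\frac\gamma3-\frac{2a}3)>0$.
\item If $0<a\le\frac12$, take $U=\frac32$. Then $\int_0^UD_u^2\,du=\frac38kc_1^2\,(4-\gamma-a)>0$.
\end{itemize}
In both cases $D_u\cdot K>0$ for $0\le u\le U$. Since $K$ is nef on $X$, there is a K\"ahler form $\omega$ on $X$ with $D_u\cdot[\omega]>0$ on this whole interval.

Let $n$ be large and even, and put $m=Un$. On $X$, define
$$M=K\otimes\OC(-n),\qquad E_{m-i}=M\otimes N^{-i}\quad(0\le i\le m).$$
The map $N\to\Omega_X$ is nonzero, because $X\to S$ is generically \'etale. It defines nonzero maps $\theta:E_j\to E_{j-1}\otimes\Omega_X$ with $\theta\wedge\theta=0$. We have $c_1(E_{m-i})=K-nD_{i/n}$. Hence
$$2\ch_2(E)=n^3\int_0^UD_u^2\,du+O(n^2)>0.$$
Each line bundle $E_j$ has negative $\omega$-degree, so it has a metric with $\tr_\omega\Theta<0$. By Theorem~\ref{nonvan}, $E$ has a nonzero seminegative pseudo-metric.

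By Lemma~\ref{cut}(b), $\mu$ lifts to a harmonic measure on $X$ with no mass over proper algebraic subsets. It is carried by vectors on which $N$ vanishes, hence by $V_M$. Proposition~\ref{reg}, with $Y=X$, gives $\deg_\mu M\le0$. In other words,
$$n\deg_\mu\xi\ge\deg_\mu K.$$
Finally $\deg_\mu K>0$, since $K$ is ample on $S$ and $X\to S$ is \'etale outside a curve.
\end{proof}

\appendix

\section{A vortex equation}\label{vortex}

We use the notation of Section~\ref{higgs}, and we put $B_h=\tr_\omega R_h$ and $\Delta=\tr_\omega i\partial\bar\partial$. A section $\sigma=\sum s_a\otimes\bar s_a$ of $\mathcal H^*$ and a metric $h$ define an endomorphism $\sigma^h=\sum h(\,\cdot\,,s_a)s_a$. If $h=k(H\,\cdot\,,\cdot\,)$, then $\sigma^h=\sigma^kH$.

We use two standard facts.
\begin{itemize}
\item For any two metrics $k$ and $h=k(H\,\cdot\,,\cdot\,)$,
\begin{equation}\label{max}
\Delta\tr H\ge\tr\bigl(H(B_k-B_h)\bigr).
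\end{equation}
This follows by taking the trace in \cite[Lemma~3.1]{Sim}.
\item A sequence of smooth metrics which converges uniformly to a continuous metric, and for which $\tr_\omega\Theta$ is uniformly bounded, is bounded in $W^{2,p}$ for every $p<\infty$ (\cite[Lemma~19]{Don}, \cite[Lemma~6.4]{Sim}).
\end{itemize}

\begin{pro}\label{solve}
Assume that $E$ has a metric $k$ with $B_k<0$. For every smooth positive definite section $\sigma$ of $\mathcal H^*$, there is a smooth metric $h$ with $B_h+\sigma^h=0$.
\end{pro}

\begin{proof}
Define $\sigma_0>0$ by $\sigma_0^k=-B_k$, and put $\sigma_t=(1-t)\sigma_0+t\sigma$. Let $I$ be the set of $t\in[0,1]$ for which $B_h+\sigma_t^h=0$ has a solution. It contains $0$. Below, $c$ and $C$ denote positive constants independent of $t$.

\emph{$I$ is open.} View the equation as the vanishing of the hermitian form $h((B_h+\sigma_t^h)\,\cdot\,,\cdot\,)$. At a solution, its linearization acts on self-adjoint endomorphisms $\eta$ preserving the grading. It has the symbol of a Laplacian, so it has index $0$. Its pairing with $\eta$ is
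$$\|\nabla^{1,0}\eta\|^2+\|[\theta^*,\eta]\|^2+\int_X\tr(\eta\,\sigma_t^h\,\eta)\,dV,$$
which is positive for $\eta\ne0$. So the linearization is invertible, and the implicit function theorem applies.

\emph{Uniform bounds.} Let $h=k(H\,\cdot\,,\cdot\,)$ be a solution. Applying \eqref{max} to the pairs $(k,h)$ and $(h,k)$ gives
\begin{align*}
\Delta\tr H&\ge\tr(H\sigma_t^kH)+\tr(HB_k)\ge c(\tr H)^2-C\tr H,\\
\Delta\tr H^{-1}&\ge-\tr(H^{-1}B_k)-\tr\sigma_t^k\ge c\tr H^{-1}-C.
\end{align*}
By the maximum principle, $H$ and $H^{-1}$ are uniformly bounded. The equation then bounds $\tr_\omega\Theta_h$.

\emph{$I$ is closed.} Let $h$ and $h'$ be solutions for $t$ and $t'$, and now write $h=h'(H\,\cdot\,,\cdot\,)$. By the uniform bounds, $f=\tr(H+H^{-1}-2)$ is comparable to $|H-1|^2$. By \eqref{max},
$$\Delta f\ge\tr\bigl((H-H^{-1})(\sigma_t^{h'}H-\sigma_{t'}^{h'})\bigr)\ge c|H-1|^2-C|t-t'|\,|H-1|,$$
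where we used $(H-1)(H-H^{-1})\ge(H-1)^2$. Evaluating at a maximum of $f$ gives $\sup|H-1|\le C|t-t'|$.

So if $t_n\in I$ tends to $t$, the corresponding solutions converge uniformly to a continuous metric. They are then bounded in $W^{2,p}$. The limit solves the equation for $t$, and it is smooth by elliptic regularity. Hence $I=[0,1]$.
\end{proof}

\end{document}
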